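\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{\bf Floquet Expansions for Linear Periodic Parabolic Equations:\\
Almost Sure Validity and a Smooth Counterexample}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper concerns the completeness problem in the Floquet theory of scalar time-periodic parabolic equations on bounded domains. We prove that, in every dimension and for almost every real periodic potential, each solution is the sum of its suitably grouped Floquet series. The series converges in operator norm at all positive times. In particular, the Floquet solutions are complete and no nonzero solution decays faster than every exponential. No smallness or spectral gap condition is imposed. We also show that the word ``almost'' cannot be dropped: in each dimension $d\ge3$, we construct periodic parabolic equations with real smooth coefficients for which these conclusions fail. For heat equations with periodic potentials, we deduce an almost sure Weyl law for the multipliers, equivalent conditions on periodic feedback stabilization with arbitrary decay rates, and the generic sufficiency of one scalar control.
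\end{abstract}

\section{Introduction}

\subsection{The problem and the motivation}

Let $T>0$. We study the equation
\begin{equation}\label{eq}
y_t-\dv\big(G(x,t)\nabla y\big)+b(x,t)\cdot\nabla y+a(x,t)y=0\ \text{ in }\Omega,
\qquad y=0\ \text{ on }\partial\Omega,
\end{equation}
under two standing assumptions.

\medskip
\noindent$(\mathcal H_1)$ The set $\Omega\subset\R^d$ is a bounded connected domain with smooth boundary. The matrix $G$ and the vector $b$ are real, smooth on $\overline\Omega\times\R$ and $T$-periodic in $t$. The matrix $G$ is symmetric and positive definite.

\medskip
\noindent$(\mathcal H_2)$ The potential $a$ belongs to the Banach space $X$ of real $T$-periodic functions in $L^\infty(\Omega\times\R)$.

\medskip
The case $G=I$, $b=0$ is the heat equation with a periodic potential. Let $\Phi(t,s)$ be the evolution system of \eqref{eq} on $H=L^2(\Omega;\C)$, and let $\cP=\Phi(T,0)$ be the Poincar\'e map. This operator is compact, and its nonzero eigenvalues are called \emph{multipliers}. We use the following terms.

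\begin{itemize}
\item A \emph{Floquet solution} is a solution $\Phi(t,0)f$, where $f$ is a generalized eigenvector of $\cP$ for a multiplier $e^{\lambda T}$. It is a finite sum $e^{\lambda t}\sum_jt^jp_j(x,t)$ with $T$-periodic $p_j$. The Floquet solutions are \emph{complete} if these $f$ span a dense subspace of $H$.
\item A \emph{small solution} is a nonzero solution on $[0,\infty)$ such that $e^{\gamma t}\|y(t)\|\to0$ as $t\to\infty$, for every $\gamma>0$.
\end{itemize}

We ask whether the Floquet solutions describe all solutions of \eqref{eq}, as they do for ordinary differential equations. There are two reasons for this question.

The first comes from control theory. Wang and Xu \cite{WX} characterized periodic feedback stabilizability by the position of the attainable subspace relative to the unstable Floquet solutions, and by a unique continuation test for the unstable Floquet solutions of the dual equation (see also \cite{Lun,BMRR}). Each such criterion involves finitely many multipliers. To learn what the criteria say about the whole state space, as in Fattorini's theorem for autonomous equations \cite{Fat}, one needs completeness. Compactness does not provide it. It does not even imply that the sequence of multipliers, written as $\{\lambda_j\}_{j=1}^\infty$ in \cite{WX}, is infinite.

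Second, completeness is a long-standing problem in the theory of periodic evolution equations; see Kuchment \cite[Chapter 5]{Kbook} and \cite{Ksurvey}. It holds for the one-dimensional heat equation with a periodic potential \cite{CLM}. The abstract theorems of \cite{Mil,Kbook} need a small perturbation or large gaps in the spectrum of the elliptic operator. On a few special domains, spatial averaging \cite{MS} is a substitute for gaps. To our knowledge, nothing comparable is available for a large potential on a general domain with $d\ge2$. In the negative direction, periodic equations with small solutions have been constructed in abstract Hilbert spaces \cite{EKZ} and for systems on a circle \cite{KZ}. The scalar examples of \cite{Mes,Row} are not periodic in time.

\subsection{Main results}

We need some preliminaries.

\medskip
\noindent(I) \emph{Notations.} The norm and inner product of $H$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. The same symbols are used for $H\times H$, and $\|\cdot\|$ also denotes operator norms. We write $\Phi_a$ when the potential has to be displayed. The Fr\'echet space $X\cap C^\infty(\overline\Omega\times\R)$ is denoted by $X^\infty$.

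\medskip
\noindent(II) \emph{The dual equation.} The functions $\psi(t)=\Phi(s,t)^*g$, $t\le s$, solve
\begin{equation}\label{dual}
-\psi_t-\dv(G\nabla\psi)-b\cdot\nabla\psi+(a-\dv b)\psi=0\ \text{ in }\Omega,
\qquad\psi=0\ \text{ on }\partial\Omega .
\end{equation}
Replacing $t$ by $-t$ gives the \emph{reversed dual equation}. It is of the form \eqref{eq}, and its Poincar\'e map is $\cP^*$.

\medskip
\noindent(III) \emph{Floquet expansions.} For $r>0$, let $\Pi(r)$ be the spectral projection of $\cP$ for the multipliers of modulus larger than $r$. It has finite rank, and $\Phi(t,0)\Pi(r)f$ is a partial sum of the Floquet series of $\Phi(t,0)f$. We say that \eqref{eq} \emph{has a Floquet expansion} if there is a sequence $r_k\to0$ such that
\[
\big\|\Phi(t,0)-\Phi(t,0)\Pi(r_k)\big\|\to0\qquad\text{for every }t>0 .
\]

Our main results are the next two theorems.

\begin{theorem}\label{th1}
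Let $\omega\subset\Omega$ be nonempty and open. There is a compactly supported probability measure $\nu$ on $X^\infty$, carried by functions supported in $\omega\times\R$ and giving positive mass to every neighborhood of $0$, with the following property. For all $G,b$ as in $(\mathcal H_1)$, all $a_0\in X$ and $\nu$-almost every $h$, Equation \eqref{eq} with $a=a_0+h$ satisfies:

\noindent$(a)$ For each large integer $k$ there is $r_k\in(e^{-k-1},e^{-k})$ such that no multiplier has modulus $r_k$ and
\begin{equation}\label{res}
\|\mu(\mu I-\cP)^{-1}\|\le\exp(k^{2/3}),\quad\text{when }|\mu|=r_k .
\end{equation}

\noindent$(b)$ The equation has a Floquet expansion. More precisely, there are $C,c>0$ such that
\begin{equation}\label{rate}
\big\|\Phi(t,0)-\Phi(t,0)\Pi(r_k)\big\|\le C\exp(k^{2/3}-ckt)\quad\text{for all }t\ge0\text{ and all large }k .
\end{equation}

\noindent$(c)$ Both the equation and its reversed dual have complete Floquet solutions and no small solutions.

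Moreover, for given $G$ and $b$, the potentials for which \eqref{eq} has a Floquet expansion and satisfies $(c)$ form a residual subset of $X$.
\end{theorem}

\begin{theorem}\label{th2}
Let $d\ge3$, and let $\overline\Omega\subset\R^d$ be a smooth solid torus, diffeomorphic to $S^1\times\overline B^{\,d-1}$. There are $G,b$ as in $(\mathcal H_1)$ and $a\in X^\infty$ such that \eqref{eq} has infinitely many linearly independent real solutions satisfying
\[
\|y(t)\|\le C_ye^{-ct^3},\quad t\ge0,
\]
with $c>0$. For the reversed dual equation, the closed span of the initial values of the Floquet solutions has infinite codimension in $H$.
\end{theorem}

We add several comments.

\begin{itemize}
\item Theorem \ref{th1} says that $(a)$--$(c)$ hold for almost every potential in the sense of prevalence \cite{HSY}. By Fubini's theorem, they hold almost surely for any random potential whose law is quasi-invariant under translations by $X^\infty$. Gaussian Fourier series with sufficiently fast power-law decay of the variances are examples.

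\item The proof of Theorem \ref{th1} lifts small singular values by a sequence of ever smaller perturbations. This idea is due to Sj\"ostrand \cite{Sj}, who used it for elliptic operators that equal their transposes. That symmetry makes the approximate kernel overlap the approximate cokernel, and \eqref{eq} does not have it. We obtain the overlap from the unique continuation estimate of Escauriaza, Fern\'andez and Vessella \cite{EFV}, at a cost much smaller than $e^k$. We then pass from single points to whole circles by fractional moments, a device known from localization theory \cite{AM}.

\item In Theorem \ref{th2} the Poincar\'e map acts on a subspace as a weighted shift, as in \cite{EKZ,KZ}. The point is to produce the shift with one real scalar equation and smooth coefficients. To our knowledge, both theorems are new.

\item The matrix $G$ in Theorem \ref{th2} depends on time. We do not decide whether exceptional potentials exist when $G=I$ and $b=0$, or when $d=2$.
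\end{itemize}

Section 2 proves the overlap estimate. Section 3 constructs $\nu$ and estimates the resolvent. The two theorems are proved in Section 4. Section 5 treats heat equations and their stabilization.

\section{Frequency, unique continuation and overlap}

Write $B_s=B(x_*,s)$, where $x_*$ and $\rho\in(0,1)$ are fixed so that $B_{4\rho}\subset\omega$. In this section and the next, $\|a\|_\infty\le M$. The positive constants $C,c$, and the meaning of ``$k$ is large'', depend only on $\Omega,G,b,T,x_*,\rho$ and $M$. Solutions may be complex. By (II), every estimate also applies to \eqref{dual}, with time reversed.

The first lemma collects standard facts. Its proof is in the Appendix.

\begin{lemma}\label{basic}
$(a)$ If $0\le t-s\le2T$, $h\in X$ and $\|h\|_\infty\le1$, then $\|\Phi_a(t,s)\|\le C$ and
\[
\Big\|\Phi_{a+h}(t,s)-\Phi_a(t,s)+\int_s^t\Phi_a(t,r)h(r)\Phi_a(r,s)\,dr\Big\|\le C\|h\|_\infty^2 .
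\]

\noindent$(b)$ The operators $\Phi(t,s)$ are injective. For a nonzero solution $y$, the frequency $N=\langle G\nabla y,\nabla y\rangle/\|y\|^2$ satisfies, after the initial time,
\begin{equation}\label{freq}
N'\le CN,\qquad \big|(\log\|y\|)'+N\big|\le C .
\end{equation}
If $G=I$ and $b=0$, then $N'\le C$.

\noindent$(c)$ There is $c\in(0,1/T]$ such that $\|y(t)\|\le C\|y(0)\|^{1-ct}\|y(T)\|^{ct}$ for $0\le t\le T$.

\noindent$(d)$ For $k\ge1$, at most $Ck^{d/2}$ multipliers have modulus at least $e^{-k}$.

\noindent$(e)$ Let $y$ be a solution in $Q_r=B(x_0,r)\times(t_0-r^2,t_0]$, where $r\le1$ and $B(x_0,r)\subset\Omega$. Then
\[
\sup_{Q_{r/2}}|y|+r^{1/2}[y]_{Q_{r/2}}\le Cr^{-d/2}\sup_{t_0-r^2<t\le t_0}\|y(t)\|_{L^2(B(x_0,r))},
\]
where $[\,\cdot\,]$ is the H\"older seminorm of order $1/2$ for the distance $|x-x'|+|t-t'|^{1/2}$.
\end{lemma}

We will use the two-sphere one-cylinder inequality of \cite{EFV} (see also \cite{Ves}) in the following form. Let $Q=B(0,1)\times(-1,0]$, in any space dimension. Suppose that $u\in W^{2,1}_2(Q)$ is real and
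\[
|u_t-\dv(\tilde G\nabla u)|\le C_0(|u|+|\nabla u|),
\]
with $\tilde G$ symmetric, uniformly positive definite and Lipschitz in $(x,t)$. Then, for $0<r\le\kappa/2$,
\begin{equation}\label{efv}
\|u(0)\|_{L^2(B(0,\kappa))}\le C\|u(0)\|_{L^2(B(0,r))}^{\theta}\|u\|_{L^2(Q)}^{1-\theta},
\qquad\theta=\frac1{C\log(1/r)} .
\end{equation}
Here $\kappa\in(0,1/2)$ and $C$ depend only on the dimension, $C_0$, and the ellipticity and Lipschitz constants.

\begin{lemma}\label{uc}
Let $\Lambda\ge1$. Suppose that $y$ solves \eqref{eq} on $[t_0-T/4,t_0]$, with $\|y(t_0)\|=1$ and $\|y(t)\|\le e^{\Lambda(t_0-t)}$. Then
\[
\|y(t_0)\|_{L^2(B(x_0,r))}\ge r^{C\sqrt\Lambda},\quad\text{when }x_0\in\overline B_{2\rho}\text{ and }0<r\le c .
\]
\end{lemma}

\begin{proof}
We add a variable, as is customary for eigenfunctions. The function
\[
Y(x,s,t)=e^{\Lambda(t-t_0)+\sqrt\Lambda\,s}\,y(x,t)
\]
solves $Y_t-Y_{ss}-\dv(G\nabla Y)+b\cdot\nabla Y+aY=0$. The coefficients of this equation do not involve $\Lambda$. The norm of $Y(t)$ in $L^2(\Omega\times(-2,2))$ is at most $K=2e^{2\sqrt\Lambda}$.

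After a fixed rescaling, \eqref{efv} applies to the real and imaginary parts of $Y$ near interior points. It also applies near $\partial\Omega\times[-1,1]$. To see this, use boundary normal coordinates for the metric $G(\cdot,t)^{-1}$. They depend smoothly on $t$, so the change of variables adds only bounded lower order terms. In these coordinates $G^{dd}=1$ and $G^{dj}=0$ for $j<d$. Hence the odd extension of $Y$ satisfies the required differential inequality, with the evenly extended matrix, which is Lipschitz.

Let $\mathcal B\subset\Omega\times(-1,1)$ be a fixed ball. Apply \eqref{efv}, with fixed radii, along finitely many chains of overlapping balls which start at $\mathcal B$ and cover $\overline\Omega\times[-1,1]$. This gives a fixed $\theta_0\in(0,1)$ with
\[
1\le\|Y(t_0)\|_{L^2(\Omega\times(-1,1))}\le C\|Y(t_0)\|_{L^2(\mathcal B)}^{\theta_0}K^{1-\theta_0}.
\]
So $\|Y(t_0)\|_{L^2(\mathcal B)}\ge e^{-C\sqrt\Lambda}$. By compactness, this bound is uniform over balls of a fixed small radius centered at $(x_0,0)$, $x_0\in\overline B_{2\rho}$. One more use of \eqref{efv}, now with a small radius $r$, yields
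\[
\|Y(t_0)\|_{L^2(B((x_0,0),r))}\ge e^{-C\sqrt\Lambda\log(1/r)} .
\]
The left side is at most $e^{\sqrt\Lambda}\|y(t_0)\|_{L^2(B(x_0,r))}$.
\end{proof}

For a large integer $k$, put
\[
w=\frac1k,\qquad R_k=\overline B_{2\rho}\times\Big[\frac w4,\frac{3w}4\Big],\qquad
R_k'=\overline B_{3\rho}\times\Big[\frac w8,\frac{7w}8\Big].
\]
By Lemma \ref{basic}$(e)$ with $r=c\sqrt w$, every solution on $[0,w]$ satisfies
\begin{equation}\label{holder}
|y(p)|\le k^C\|y(0)\|,\qquad |y(p)-y(p')|\le k^C|p-p'|^{1/4}\|y(0)\|,\qquad p,p'\in R_k' .
\end{equation}
The same holds for solutions $\psi$ of \eqref{dual}, with $\|\psi(w)\|$ on the right.

\begin{lemma}\label{overlap}
Let $k$ be large. Let $y$ solve \eqref{eq} on $[-T/2,w]$, and let $\psi$ solve \eqref{dual} on $[0,w+T/2]$. Assume that
\[
\|y(0)\|=\|\psi(w)\|=1,\qquad\|y(-T/2)\|\le e^{2k},\qquad\|\psi(w+T/2)\|\le e^{2k}.
\]
Then $\|\nabla y(0)\|^2\le Ck$, and there is a point $p\in R_k$ with
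\[
\min\{|y(p)|,|\psi(p)|\}\ge\exp(-C\sqrt k\log k).
\]
\end{lemma}

\begin{proof}
By \eqref{freq}, $\int_{-T/2}^0N\,dt\le2k+C$. So $N\le Ck$ at some time in $(-T/2,-T/4)$, and therefore on all of $[-T/4,w]$. This proves the first claim. It also gives $|(\log\|y\|)'|\le Ck$ on that interval. Hence, for each $t_0\in[0,w]$, we have $c\le\|y(t_0)\|\le C$, and Lemma \ref{uc} applies to $y/\|y(t_0)\|$ with $\Lambda=Ck$. The same is true of $\psi$.

For $0\le j\le k$, let $m_j$ be the maximum of $|y|$ on
\[
D_j=\overline B_{\rho(1+j/(2k))}\times\Big[\frac w2-\frac{jw}{4k},\,\frac w2\Big]\subset R_k .
\]
Lemma \ref{uc} gives $m_0\ge e^{-C\sqrt k}$, while $m_k\le k^C$. Thus $m_k<2^km_0$, and $m_{j+1}\le2m_j$ for some $j<k$.

Let $(x_0,t_0)\in D_j$ be a point where $|y|=m_j$. The backward parabolic cylinder of radius $c/k$ at this point lies in $D_{j+1}$. By Lemma \ref{basic}$(e)$, with a smaller $c$,
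\[
|y(x,t_0)|\ge m_j/2\ge e^{-C\sqrt k},\quad\text{when }|x-x_0|\le c/k .
\]
Lemma \ref{uc}, applied to $\psi$, gives a point $x$ in this ball with $|\psi(x,t_0)|\ge\exp(-C\sqrt k\log k)$.
\end{proof}

\section{Random perturbations of the potential}

This section contains two propositions. The first shows that one small random perturbation removes a fixed fraction of the small singular values. The second iterates it.

Set
\begin{equation}\label{param}
\eta=\eta_k=\exp(-k^{3/5}),\qquad\ell=\eta^{24},\qquad q=24(d+1)+6,\qquad\alpha=3q+5 .
\end{equation}
Partition $\R^{d+1}$ into cubes of side $\ell$, and index those meeting $R_k$ by $i\in I_k$. Fix a nonzero $\chi\in C_c^\infty((0,1)^{d+1})$ with $0\le\chi\le1$. Let $\chi_{k,i}$ be its rescaled copy in the $i$-th cube, extended $T$-periodically in time. Choose $k_0=k_0(d,\rho,T)\ge3$ so that, for $k\ge k_0$, we have $w<T/4$ and these cubes lie in $R_k'$.

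For $z\in\C$, define an operator on $H\times H$ by
\begin{equation}\label{block}
\cM_a(f_0,f_1)=\big(f_0-z\Phi_a(T,w)f_1,\ f_1-\Phi_a(w,0)f_0\big).
\end{equation}
It differs from the identity by a compact operator. If $\cM_a(f_0,f_1)=(f,0)$, then $(I-z\cP)f_0=f$. Therefore
\begin{equation}\label{compare}
\|(I-z\cP)^{-1}\|\le\|\cM_a^{-1}\|,
\end{equation}
where the norm of a nonexistent inverse is $+\infty$. The advantage of \eqref{block} is that a perturbation acting during $(0,w)$ is not multiplied by the large number $z$. Indeed, if $h=0$ for $w\le t\le T$ and $\|h\|_\infty\le1$, then
\begin{equation}\label{lip}
\|\cM_{a+h}-\cM_a\|\le C\|h\|_\infty .
\end{equation}
For $0<\tau<1$, let $n(a,\tau)$ be the number of eigenvalues of $\cM_a^*\cM_a$ in $[0,\tau^2)$, counted with multiplicity.

\begin{proposition}\label{step}
Let $k$ be large, $e^k\le|z|\le e^{k+1}$ and $0<\tau\le\eta^\alpha$. Then $n(a,\tau)\le Ck^{d/2}$. Moreover, let
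\[
h=\delta\sum_{i\in I_k}\xi_i\chi_{k,i},\qquad\delta=\tau\eta^\alpha,
\]
where the $\xi_i$ are independent and uniformly distributed on $[-1,1]$. Then
\[
\E\,n(a+h,\tau\eta^{2\alpha})\le\tfrac56\,n(a,\tau).
\]
\end{proposition}

\begin{proof}
Write $\cM=\cM_a$ and $m=n(a,\tau)$. Let $U$ and $V$ be the spectral subspaces of $\cM^*\cM$ and $\cM\cM^*$ for $[0,\tau^2)$. Both have dimension $m$, because $\cM$ has index zero. We have $\cM U\subset V$ and $\cM U^\perp\subset V^\perp$, and $\|\cM f\|\ge\tau\|f\|$ on $U^\perp$. If $m=0$, the claim follows from \eqref{lip}. So let $m\ge1$. Determinants and singular values of forms on $U\times V$ refer to orthonormal bases. The proof has four steps.

\medskip
\noindent\emph{Step 1. To associate exact solutions with $U$ and $V$.}

For $f=(f_0,f_1)\in U$ and $g=(g_0,g_1)\in V$, define
\[
y_f(t)=z\Phi(t+T,w)f_1\quad(t\ge w-T),\qquad
\psi_g(t)=\bar z\,\Phi(T,t)^*g_0\quad(t\le T).
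\]
These functions solve \eqref{eq} and \eqref{dual}, respectively. Note that
\[
\cM^*g=\big(g_0-\Phi(w,0)^*g_1,\ g_1-\bar z\Phi(T,w)^*g_0\big).
\]
From $\|\cM f\|\le\tau\|f\|$ and $\|\cM^*g\|\le\tau\|g\|$ we get $\|f_0\|\ge c\|f\|$, $\|g_1\|\ge c\|g\|$ and
\begin{equation}\label{close}
\|y_f(0)-f_0\|\le\tau\|f\|,\qquad\|\psi_g(w)-g_1\|\le\tau\|g\|.
\end{equation}
Hence $\|y_f(0)\|$ is comparable to $\|f\|$, and $\|\psi_g(w)\|$ to $\|g\|$. Also
\[
\|y_f(-T/2)\|\le Ce^k\|f\|,\qquad\|\psi_g(w+T/2)\|\le Ce^k\|g\|.
\]
So Lemma \ref{overlap} applies after normalization.

The functions $y_f(0)$ form an $m$-dimensional subspace of $H^1_0(\Omega)$ on which $\|\nabla y\|^2\le Ck\|y\|^2$. The min-max principle gives $m\le Ck^{d/2}$. Since $\sqrt k\log k=o(k^{3/5})$, the lemma also shows that for all unit vectors $f\in U$ and $g\in V$,
\begin{equation}\label{point}
|y_f(p)|\ge\eta\quad\text{and}\quad|\psi_g(p)|\ge\eta\quad\text{at some common point }p\in R_k .
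\end{equation}

\medskip
\noindent\emph{Step 2. To reduce the problem to a form on $U\times V$.}

Put $J=\cM_{a+h}-\cM$ and
\[
S_\xi(f,g)=\langle\cM f,g\rangle+\int_0^w\!\!\int_\Omega h\,y_f\,\overline{\psi_g}\,dx\,dt .
\]
Then $\|S_\xi\|\le2\tau$. By Lemma \ref{basic}$(a)$, \eqref{close} and $\tau\le\eta^\alpha$,
\begin{equation}\label{first}
\big|\langle(\cM+J)f,g\rangle-S_\xi(f,g)\big|\le C(\delta^2+\tau\delta)\|f\|\|g\|\le C\tau\eta^{2\alpha}\|f\|\|g\|.
\end{equation}

Suppose that $\|(\cM+J)F\|\le\tau\eta^{2\alpha}\|F\|$. Write $F=f+f'$ with $f\in U$ and $f'\in U^\perp$. Projection onto $V^\perp$ gives $\tau\|f'\|\le C\delta\|F\|$. Thus $\|f'\|\le C\eta^\alpha\|F\|$ and $\|f\|\ge\|F\|/2$. For $g\in V$,
\[
|\langle(\cM+J)f,g\rangle|=|\langle(\cM+J)F,g\rangle-\langle Jf',g\rangle|\le C\tau\eta^{2\alpha}\|f\|\|g\| .
\]
Together with \eqref{first} and the min-max principle, this proves that
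\begin{equation}\label{reduce}
n(a+h,\tau\eta^{2\alpha})\le m-\#\{\text{singular values of }S_\xi\text{ that are }\ge\tau\eta^{2\alpha-1}\}.
\end{equation}

\medskip
\noindent\emph{Step 3. To find a direction in which $S_\xi$ varies with large rank.}

We choose $p_1,\dots,p_m\in R_k$ successively. Given $p_1,\dots,p_{j-1}$, let $U_j\subset U$ and $V_j\subset V$ consist of the vectors for which $y_f$ and $\psi_g$, respectively, vanish at these points. By induction, both spaces have dimension $m-j+1$. Take a unit vector in each, and let $p_j$ be given by \eqref{point}.

Let $f^j\in U_j\ominus U_{j+1}$ and $g^j\in V_j\ominus V_{j+1}$ be unit vectors. They form orthonormal bases of $U$ and $V$. Each maximizes the modulus of the value at $p_j$ over the unit sphere of $U_j$ or $V_j$. So the matrices $(y_{f^j}(p_i))$ and $(\psi_{g^j}(p_i))$ are triangular, with diagonal entries of modulus at least $\eta$. Consequently the form
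\[
W_0(f,g)=\sum_{j=1}^my_f(p_j)\overline{\psi_g(p_j)}
\]
satisfies $|\det W_0|\ge\eta^{2m}$. By \eqref{holder}, $\|W_0\|\le mk^C\le\eta^{-1}$. It follows that at least $r=\lceil m/2\rceil$ singular values of $W_0$ are at least $\eta^5$.

By \eqref{holder}, for unit $f$ and $g$ the functions $y_f$ and $\psi_g$ oscillate by at most $k^C\eta^6$ on each cube. In particular, the $p_j$ lie in distinct cubes, with indices $i_1,\dots,i_m$. Define
\[
W(f,g)=\sum_{j=1}^m\int_0^w\!\!\int_\Omega\chi_{k,i_j}\,y_f\,\overline{\psi_g}\,dx\,dt .
\]
The form $W/(\ell^{d+1}\int\chi)$ differs from $W_0$ by at most $mk^C\eta^6\le\eta^5/2$ in norm. By \eqref{param}, at least $r$ singular values of $W$ are at least $\eta^q$.

Choose $r$-dimensional subspaces $U'\subset U$ and $V'\subset V$ spanned by corresponding singular vectors. They do not depend on $\xi$. Let $S'_\xi$ be the restriction of $S_\xi$ to $U'\times V'$, and let $\mathbf e\in\R^{I_k}$ be the indicator vector of $\{i_1,\dots,i_m\}$. Since $S_{\xi+s\mathbf e}=S_\xi+s\delta W$, the polynomial $s\mapsto\det S'_{\xi+s\mathbf e}$ has degree $r$, with leading coefficient of modulus at least $(\delta\eta^q)^r$.

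\medskip
\noindent\emph{Step 4. To average in this direction.}

Condition on the line $\xi+\R\mathbf e$. The parameter $s$ is then uniform on an interval of half-length
\[
L\ge\min_{j\le m}(1-|\xi_{i_j}|).
\]
The expected logarithm of the minimum of $m$ independent uniform variables on $[0,1]$ is $-\sum_{j\le m}1/j$. So $\E\log L\ge-1-\log m$. For any $s_0\in\C$, the mean of $\log|s-s_0|$ over the interval is at least $\log L-1$. Factoring the polynomial, we obtain
\[
\E\log|\det S'_\xi|\ge r\big(\log(\delta\eta^q)-2-\log m\big).
\]
Let $\sigma_1,\dots,\sigma_r$ be the singular values of $S'_\xi$. For large $k$, the last inequality gives
\[
\E\sum_{j=1}^r\log\frac{2\tau}{\sigma_j}\le r(\alpha+q+1)\log\frac1\eta .
\]
All the terms are nonnegative. Each $\sigma_j<\tau\eta^{2\alpha-1}$ contributes at least $(2\alpha-1)\log(1/\eta)$. The expected number of such $\sigma_j$ is therefore at most
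\[
r\,\frac{\alpha+q+1}{2\alpha-1}=\frac{2r}3 .
\]
Restricting a form does not increase its singular values. By \eqref{reduce},
\[
\E\,n(a+h,\tau\eta^{2\alpha})\le m-r/3\le5m/6 .\qedhere
\]
\end{proof}

We now define $\nu$. Let $j_k=\lceil\log k\rceil$, and let the $\xi_{k,j,i}$ be independent and uniform on $[-1,1]$. Put
\begin{equation}\label{series}
h=\sum_{k\ge k_0}\sum_{j\ge j_k}h_{k,j},\qquad
h_{k,j}=\eta_k^{(2j+1)\alpha}\sum_{i\in I_k}\xi_{k,j,i}\,\chi_{k,i}.
\end{equation}
For each $n$ we have $\|h_{k,j}\|_{C^n}\le C_n\eta_k^{(2j+1)\alpha-24n}$. Since $j_k\to\infty$, the series converges in $X^\infty$, uniformly in the coefficients. Its law $\nu$ therefore has compact support and charges every neighborhood of $0$. It does not depend on $G$, $b$ or $a_0$. Increasing $k_0$, we may assume that $\sum\|h_{k,j}\|_\infty\le1$.

\begin{proposition}\label{moment}
Let $\|a_0\|_\infty\le M-1$, and let $\cP$ be the Poincar\'e map for $a_0+h$, with $h$ given by \eqref{series}. Put $s_k=\log(11/10)/(2\alpha k^{3/5})$. Then, for large $k$,
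\[
\E\,\|(I-z\cP)^{-1}\|^{s_k}\le k^C,\quad\text{when }e^k\le|z|\le e^{k+1}.
\]
\end{proposition}

\begin{proof}
For $j\ge j_k$, set
\[
\tau_j=\eta_k^{2j\alpha},\qquad a^{(j)}=a_0+h-\sum_{j'\ge j}h_{k,j'},\qquad n_j=n(a^{(j)},\tau_j).
\]
Then $a^{(j+1)}=a^{(j)}+h_{k,j}$, and $h_{k,j}$ is independent of $a^{(j)}$. Proposition \ref{step}, applied conditionally on $a^{(j)}$, gives $\E n_{j+1}\le\frac56\E n_j$. It also gives $n_{j_k}\le Ck^{d/2}$.

By \eqref{lip}, $\|\cM_{a_0+h}-\cM_{a^{(j)}}\|\le C\tau_j\eta_k^\alpha\le\tau_j/2$. So $n_j=0$ implies $\|\cM_{a_0+h}^{-1}\|\le2/\tau_j$. In view of \eqref{compare},
\[
\mathbb P\big(\|(I-z\cP)^{-1}\|>2/\tau_j\big)\le\E n_j\le Ck^{d/2}(5/6)^{j-j_k}.
\]
Since $\tau_j^{-s_k}=(11/10)^j$ and $\frac{11}{10}\cdot\frac56<1$, summation over $j$ bounds the moment by $Ck^{d/2}(11/10)^{j_k}$. This is at most $k^C$.
\end{proof}

\section{The proof of Theorem \ref{th1} and Theorem \ref{th2}}

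\begin{proof}[Proof of Theorem \ref{th1}]
$(a)$: Put $R(\zeta)=(I-e^\zeta\cP)^{-1}$. This is a meromorphic function of $\zeta$ with period $2\pi i$. By Proposition \ref{moment}, Markov's inequality and the Borel--Cantelli lemma, almost surely
\[
\int_k^{k+1}\!\!\int_0^{2\pi}\|R(u+iv)\|^{s_k}\,dv\,du\le k^{C+2}\quad\text{for all large }k .
\]
By Lemma \ref{basic}$(d)$, there is $E_k$ such that the strip $|\operatorname{Re}\zeta-E_k|\le k^{-d}$ lies in $\{k<\operatorname{Re}\zeta<k+1\}$ and contains no pole. In this strip $\log\|R\|$ is subharmonic, and hence so is $\|R\|^{s_k}$. The sub-mean value inequality on discs of radius $k^{-d}$ gives $\|R\|^{s_k}\le k^{C'}$ on the line $\operatorname{Re}\zeta=E_k$. On that line,
\[
\|R(\zeta)\|\le\exp(Ck^{3/5}\log k)\le\exp(k^{2/3})
\]
for large $k$. This is \eqref{res}, with $r_k=e^{-E_k}$.

\medskip
$(b)$: For $n\ge0$,
\[
\cP^n(I-\Pi(r_k))=\frac1{2\pi i}\oint_{|\mu|=r_k}\mu^n(\mu I-\cP)^{-1}d\mu .
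\]
Therefore
\begin{equation}\label{powers}
\|\cP^n(I-\Pi(r_k))\|\le\exp(k^{2/3}-nk).
\end{equation}
Interpolating between $nT$ and $(n+1)T$ by Lemma \ref{basic}$(c)$, we get \eqref{rate}.

\medskip
$(c)$: We use only that $\cP\Pi(r_k)\to\cP$ in norm. The range of $\cP$ is dense, because $\cP^*$ is injective. The range of $\cP\Pi(r_k)$ is spanned by generalized eigenvectors. Hence the Floquet solutions are complete.

Next suppose that $\|\cP^nf\|^{1/n}\to0$. Since $\cP$ commutes with $\Pi(r)$ and is invertible on its finite-dimensional range,
\begin{equation}\label{small}
\Pi(r)f=0\quad\text{for all }r>0 .
\end{equation}
So $\cP f=\lim\cP\Pi(r_k)f=0$, and $f=0$. Thus there are no small solutions. Taking adjoints gives both statements for the reversed dual equation.

\medskip
Finally, let $\mathcal O_k$ be the set of $a\in X$ for which there is $E>k$ with $\|(I-z\cP)^{-1}\|<\exp(E^{2/3})$ on $|z|=e^E$. This set is open, since $\cP$ depends continuously on $a$. It is dense by $(a)$. For $a\in\bigcap_k\mathcal O_k$, the proofs of $(b)$ and $(c)$ apply along a sequence of circles. They give a Floquet expansion and $(c)$.
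\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Let $F=\{x\in S^{d-1}:x_d\ge0\}$ be the closed hemisphere, with Laplacian $\Delta_F$. We identify $\overline\Omega$ with $S^1\times F$ and use coordinates $(\theta,x)$, where $\theta\in\R/2\pi\mathbb Z$. Under this identification, any second order uniformly parabolic equation with real smooth coefficients takes the form \eqref{eq}. Its period can be adjusted by rescaling time. Let $Z=x_1\partial_2-x_2\partial_1$, and let $\mathcal R_\theta$ be the group of rotations of $F$ generated by $Z$.

\medskip
\noindent\emph{Step 1. To reverse the angular momentum of a solution on $F$.}

We construct smooth complex functions $v_s$ on $F$, and real differential operators $K_s$ of order at most two with coefficients smooth in $(x,s)\in F\times[0,2\pi]$, such that
\begin{gather}
-\Delta_Fv_s=\sigma v_s,\qquad v_s|_{\partial F}=0,\qquad K_sv_s=\partial_sv_s,\label{flip1}\\
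v_{2\pi}=v_0\ne0,\qquad v_\pi=\overline{v_0},\qquad Zv_0=imv_0 .\label{flip2}
\end{gather}
Here $\sigma>0$ and $m$ is a positive integer.

If $d\ge4$, take
\[
v_s=x_d\big(x_1+i(x_2\cos s+x_3\sin s)\big),\qquad K_s=x_3\partial_2-x_2\partial_3,
\]
with $\sigma=2d$ and $m=1$.

If $d=3$, take $v_s=x_3V_s$, where
\[
V_s=x_1^2-x_2^2+i\big(2x_1x_2\cos s+(3x_1^2+3x_2^2-2x_3^2)\sin s\big).
\]
Each $v_s$ is a harmonic cubic. So all the conditions not involving $K_s$ hold, with $\sigma=12$ and $m=2$. By a partition of unity, it suffices to find $K_s$ near each point $(x,s)$.

Let $x$ be an interior point. A nontrivial real combination of $\operatorname{Re}v_s$ and $\operatorname{Im}v_s$ is $x_3$ times a nonzero quadratic form. By homogeneity, it cannot vanish at $x$ together with its first and second derivatives along the sphere. Hence $v_s$ and its derivatives of order at most two span $\C$ over $\R$ at $x$. Near $(x,s)$, the function $\partial_sv_s$ is then a combination of two of them with smooth real coefficients.

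Let $x$ be a boundary point. In the angular coordinate $\phi$ of $\partial F$,
\[
V_s=\cos2\phi+i(\sin2\phi\cos s+3\sin s).
\]
A nonzero combination of $1$, $\cos2\phi$ and $\sin2\phi$ has no triple zero. So $V_s$, $ZV_s$ and $Z^2V_s$ span $\C$ over $\R$ at $x$. Locally, $\partial_sV_s=(c_0+c_1Z+c_2Z^2)V_s$ with smooth real $c_j$. Since $Zx_3=0$, the same identity holds for $v_s$. This proves \eqref{flip1}.

Now let $s(t)$ be smooth, with $|s'|$ small. Then the equation
\begin{equation}\label{flipeq}
y_t=\partial_\theta^2y+\Delta_Fy+s'(t)K_{s(t)}y
\end{equation}
is uniformly parabolic. For \emph{every} $n\in\mathbb Z$, it has the solution $e^{-(n^2+\sigma)t}e^{in\theta}v_{s(t)}(x)$.

\medskip
\noindent\emph{Step 2. To build one period.}

Consider also the uniformly parabolic equation
\begin{equation}\label{twist}
y_t=(\partial_\theta+\beta(t)Z)^2y+\Delta_Fy .
\end{equation}
Its right side multiplies $e^{in\theta}v_0$ by $-(n+m\beta)^2-\sigma$, and $e^{in\theta}v_\pi$ by $-(n-m\beta)^2-\sigma$. Introduce the global coordinates $(\theta,x')$ with $x'=\mathcal R_{-\theta}x$. In them, \eqref{twist} with $\beta=1$ becomes $y_t=\partial_\theta^2y+\Delta_Fy$. By \eqref{flip2},
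\[
v_0(x)=e^{im\theta}v_0(x'),\qquad v_\pi(x')=e^{im\theta}v_\pi(x).
\]

One period consists of four stages. We follow the solution starting from $e^{in\theta}v_0(x)$, up to positive factors.
\begin{enumerate}
\item Use \eqref{twist}, with $\beta$ increasing from $0$ to $1$. The state remains $e^{in\theta}v_0(x)=e^{i(n+m)\theta}v_0(x')$.
\item Use \eqref{flipeq} in the coordinates $(\theta,x')$, with $s$ increasing from $0$ to $\pi$. The state becomes $e^{i(n+m)\theta}v_\pi(x')=e^{i(n+2m)\theta}v_\pi(x)$.
\item Use \eqref{twist}, with $\beta$ decreasing from $1$ to $0$. The state remains $e^{i(n+2m)\theta}v_\pi(x)$.
\item Use \eqref{flipeq} in the coordinates $(\theta,x)$, with $s$ increasing from $\pi$ to $2\pi$. The state becomes $e^{i(n+2m)\theta}v_0(x)$.
\end{enumerate}
Take $\beta$ and $s$ constant near the ends of each stage. The stages then join into an equation with real smooth coefficients, which we extend with period $T_0$, the total duration. This equation does not depend on $n$.

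\medskip
\noindent\emph{Step 3. To estimate the decay.}

Let $f_n=e^{in\theta}v_0$ with $n\ge0$. During all four stages, the positive factor decays at a rate of at least $n^2$. Hence
\[
\cP f_n=\kappa_nf_{n+2m},\qquad0<\kappa_n\le e^{-T_0n^2}.
\]
All the $f_n$ have the same norm, so
\[
\|\cP^jf_n\|\le\exp\Big(-4m^2T_0\sum_{l=0}^{j-1}l^2\Big)\|f_n\|.
\]
The coefficients are real. Thus the linearly independent initial values $\operatorname{Re}f_n$ give real solutions with the stated decay. By \eqref{small}, each $f_n$ is orthogonal to the range of every $\Pi(r)^*$. These ranges contain all generalized eigenvectors of $\cP^*$ for nonzero eigenvalues, which proves the last assertion.
\end{proof}

\section{Applications}

In this section $G=I$ and $b=0$, as in \cite[Section 5]{WX}. Let $\lambda_1\le\lambda_2\le\cdots$ be the Dirichlet eigenvalues of $-\Delta$. List the multipliers as $\mu_1,\mu_2,\dots$, by decreasing modulus and with algebraic multiplicity.

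\begin{corollary}
For every potential satisfying $(a)$ of Theorem \ref{th1}, and hence for almost every potential, there are infinitely many multipliers and
\[
-\log|\mu_j|=T\lambda_j+O(\lambda_j^{2/3}).
\]
In particular, the numbers $-T^{-1}\log|\mu_j|$ obey the Weyl law of the Dirichlet Laplacian.
\end{corollary}

\begin{proof}
Let $d_k$ be the rank of $\Pi(r_k)$. If $f$ lies in the span of the first $j$ Dirichlet eigenfunctions, Lemma \ref{basic}$(b)$ gives $\|\cP f\|\ge e^{-T\lambda_j-C}\|f\|$. By \eqref{powers}, $\Pi(r_k)$ is injective on this span when $T\lambda_j<k-k^{2/3}-C$. In that case $j\le d_k$, and so $|\mu_j|>e^{-k-1}$.

Conversely, inverting $\cP$ on the range of $\Pi(r_k)$, we have
\[
\cP^{-1}\Pi(r_k)=-\frac1{2\pi i}\oint_{|\mu|=r_k}\mu^{-1}(\mu I-\cP)^{-1}d\mu .
\]
So $\|\cP f\|\ge\exp(-k-1-k^{2/3})\|f\|$ on that range. By Lemma \ref{basic}$(b)$, the frequency of $\cP f$ is at most $(k+k^{2/3}+C)/T$. The min-max principle gives $T\lambda_{d_k}\le k+k^{2/3}+C$. Hence $|\mu_j|<e^{-k}$ when $T\lambda_j>k+k^{2/3}+C$. The two bounds prove the claim.
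\end{proof}

Next consider the controlled equation
\begin{equation}\label{control}
y_t-\Delta y+ay=D(t)u(t)\ \text{ in }\Omega,\qquad y=0\ \text{ on }\partial\Omega .
\end{equation}
Here $\mathcal U$ is a real Hilbert space, and $D\in L^\infty(\R;\mathcal L(\mathcal U,L^2(\Omega;\R)))$ is $T$-periodic. Let
\[
\mathcal V_k=\Big\{\int_0^{kT}\Phi(kT,t)D(t)u(t)\,dt:\ u\in L^2(0,kT;\mathcal U)\Big\}
\]
be the attainable subspaces. For $\mu\ne0$, consider the test
\begin{equation}\label{test}
\cP^*g=\mu g\ \text{ and }\ D(t)^*\Phi(T,t)^*g=0\text{ for a.e. }t\in(0,T)\quad\Longrightarrow\quad g=0 .
\end{equation}
By \cite[Theorem 1.1]{WX}, Equation \eqref{control} is exponentially stabilizable by a bounded $T$-periodic linear feedback if and only if \eqref{test} holds for all $|\mu|\ge1$.

\begin{corollary}\label{equiv}
Suppose that $a$ satisfies $(c)$ of Theorem \ref{th1}. Then, for every $D$, the following are equivalent:

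\noindent$(i)$ For each $\gamma>0$, some bounded $T$-periodic linear feedback stabilizes \eqref{control} with decay rate at least $\gamma$.

\noindent$(ii)$ The test \eqref{test} holds for all $\mu\ne0$.

\noindent$(iii)$ The space $\bigcup_k\mathcal V_k$ is dense in $L^2(\Omega;\R)$.
\end{corollary}

\begin{proof}
Replacing $a$ by $a-\gamma$ multiplies $\cP$ by $e^{\gamma T}$. So $(i)\Leftrightarrow(ii)$ follows from the theorem just quoted.

The orthogonal complement of $\bigcup_k\mathcal V_k$ in $H$ is
\[
\mathcal N=\{g:\ D(\cdot)^*\Phi(T,\cdot)^*\cP^{*j}g=0\text{ on }(0,T)\text{ for all }j\ge0\}.
\]
It is closed and invariant under $\cP^*$. Condition $(ii)$ says that the compact operator $\cP^*|_{\mathcal N}$ has no nonzero eigenvalue. This is clear if $\mathcal N=\{0\}$. Conversely, $(ii)$ makes $\cP^*|_{\mathcal N}$ quasinilpotent. A nonzero element of $\mathcal N$ would then give a small solution of the reversed dual equation.
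\end{proof}

By \cite[Theorem 1.2]{WX}, a stabilizable system can be stabilized through a finite-dimensional control subspace. That subspace may depend on the desired decay rate. For a generic potential, one prescribed actuator serves all rates.

\begin{corollary}
Let $\varphi\in C_c(\Omega)$ be real and nonzero. Let $\mathcal U=\R$ and $D(t)u=u\varphi$. Then $(i)$--$(iii)$ of Corollary \ref{equiv} hold for a residual set of $a\in X$.
\end{corollary}

\begin{proof}
For $a$ in the complexification $X^\C$, let $Q_a(t)g$ be the solution of $-\psi_t-\Delta\psi+a\psi=0$ with the Dirichlet condition and $\psi(T)=g$. Put
\[
Q_a=Q_a(0),\qquad O_ag=\int_\Omega\varphi\,Q_a(\cdot)g\,dx\in L^2(0,T).
\]
These operators are holomorphic in $a$, and $Q_a=\cP^*$ for real $a$. Let $\mathcal G_r\subset X$ be the set where \eqref{test} holds for all $|\mu|\ge r$. It is open, by compactness of $Q_a$. By Theorem \ref{th1} and Corollary \ref{equiv}, it suffices to show that each $\mathcal G_r$ is dense.

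Fix $a_0\in X$. Decreasing $r$, assume that $Q_{a_0}$ has no eigenvalue of modulus $r$. For $a$ in a small ball $\mathcal B\subset X^\C$ about $a_0$, the spectral subspace $\mathcal E_a$ of $Q_a$ for $|\mu|>r$ has constant dimension $n$ and a holomorphic basis. We may assume that $n\ge1$. By the Cayley--Hamilton theorem, the space
\[
\mathcal N_a=\{g\in\mathcal E_a:\ O_aQ_a^jg=0\text{ for }0\le j<n\}
\]
is invariant under $Q_a$. If $\mathcal N_a=\{0\}$ for one $a\in\mathcal B$, then some $n\times n$ minor of the defining map is a nonzero holomorphic function on $\mathcal B$. It cannot vanish on a nonempty open subset of $X$. So $a_0\in\overline{\mathcal G_r}$.

Suppose instead that $\mathcal N_a\neq\{0\}$ throughout $\mathcal B$. Choose $a$ where its dimension is minimal. Near $a$, these spaces form a holomorphic bundle. Take $0\ne g\in\mathcal N_a$ with $Q_ag=\mu g$, and let $\psi(t)=Q_a(t)g$. A nonzero solution of a heat equation with a bounded complex potential cannot vanish on $\{\varphi\ne0\}\times(0,T)$; see \cite{SS}. Hence $\varphi\psi\neq0$ on some open cylinder in $\Omega\times(0,T)$.

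Let $\vartheta$ be smooth and compactly supported in this cylinder, and put
\[
h=(\vartheta_t+\Delta\vartheta-a\vartheta)/\psi,
\]
extended by zero and then periodically. The derivative of $Q_{a+sh}(t)g$ at $s=0$ is $\vartheta(t)$, and $\vartheta(0)=0$. Choose a holomorphic section $g_s\in\mathcal N_{a+sh}$ with $g_0=g$, and let $\dot g$ be its derivative at $0$. The section $(Q_{a+sh}-\mu)g_s$ of $\mathcal E_{a+sh}$ vanishes at $s=0$. So its derivative $(Q_a-\mu)\dot g$ lies in $\mathcal E_a$. Since $|\mu|>r$, it follows that $\dot g\in\mathcal E_a$. Differentiating $O_{a+sh}g_s=0$, we find
\[
\int_\Omega\varphi\,\vartheta(x,\cdot)\,dx=-O_a\dot g\in O_a\mathcal E_a .
\]
As $\vartheta$ varies, the left sides span an infinite-dimensional space. This is a contradiction.
\end{proof}

\section*{Appendix}

\begin{proof}[The proof of Lemma \ref{basic}]
$(a)$ This follows from the energy estimate and two applications of Duhamel's formula.

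$(b)$ Write \eqref{eq} as $y'+Ay=f$, where $A=-\dv(G\nabla\,\cdot\,)$. After the initial time, $y$ lies locally in $H^1(L^2)\cap L^2(H^2)$, which justifies the classical computation of \cite{BT}. While $y\ne0$, Poincar\'e's inequality gives $N\ge c$, so $\|f\|^2\le CN\|y\|^2$. Then
\[
N'=\frac{\langle G_t\nabla y,\nabla y\rangle-2\|(A-N)y\|^2+2\operatorname{Re}\langle(A-N)y,f\rangle}{\|y\|^2}
\le\frac{\langle G_t\nabla y,\nabla y\rangle+\frac12\|f\|^2}{\|y\|^2}.
\]
This gives both bounds on $N'$. The second estimate in \eqref{freq} follows from the energy identity, since $2\operatorname{Re}\langle b\cdot\nabla y,y\rangle=-\int_\Omega(\dv b)|y|^2dx$. By \eqref{freq}, $\log\|y\|$ cannot tend to $-\infty$ in finite time. So $\Phi(t,s)$ is injective.

$(c)$ The function $e^{-Ct}N$ is nonincreasing. Hence $\int_0^tN\ge ct\int_0^TN$ with $c=e^{-CT}/T$. Now integrate the second estimate in \eqref{freq} over $(0,t)$ and over $(0,T)$.

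$(d)$ If $\|\cP f\|\ge e^{-k}\|f\|$, then \eqref{freq} gives $N(T)\le Ck$. By the min-max principle, a subspace of such $f$ has dimension at most $Ck^{d/2}$. Thus the singular values of $\cP$, in decreasing order, satisfy $\sigma_j\le\exp(C-cj^{2/d})$. Weyl's inequality $|\mu_j|^j\le\sigma_1\cdots\sigma_j$ gives a bound of the same form for the multipliers.

$(e)$ This is the rescaled interior $W^{2,1}_p$ estimate, with $p$ large, combined with the parabolic Sobolev embedding; see \cite{LSU}.
\end{proof}

\end{document}
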